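# Stability of the elliptic Harnack inequality for symmetric Dirichlet forms with jumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the elliptic Harnack inequality is stable under bounded perturbations for all regular symmetric Dirichlet forms without killing on complete, locally compact geodesic spaces. The forms may be local, of pure jump type, or mixed. Nothing is assumed about volume growth, capacities, Green functions or the shape of the jump measure. We also show that the Green kernels of the two forms are comparable, and deduce stability for long-range random walks.

## 1. Introduction

Let $(M,d)$ be a complete, locally compact geodesic space and $m$ a Radon measure with full support. Closed balls are then compact. For $B=B(x,r)$ write $\lambda B=B(x,\lambda r)$. Let $(\mathcal E,\mathcal F)$ be a regular symmetric Dirichlet form on $L^2(M,m)$ without killing part:
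$$\mathcal E(u,v)=\mathcal E^c(u,v)+\frac12\iint (u(x)-u(y))(v(x)-v(y))\,J(dx,dy).$$
Here $\mathcal E^c$ is strongly local, and either term may vanish. Let $X$ be the associated Hunt process and $\tau_U$ its exit time from $U$. As in [CKW1], a nearly Borel function $u$ is *harmonic* in an open set $O$ if, for every open $U\Subset O$, the process $u(X_{t\wedge\tau_U})$ is a uniformly integrable martingale for quasi-every (q.e.) starting point.

Fix $R_0\in(0,\infty]$ with $R_0\le\operatorname{diam}(M)/4$. The *elliptic Harnack inequality* (EHI) holds if there are $\delta\in(0,1)$ and $C_H$ such that
$$\operatorname*{ess\,sup}_{\delta B}u\le C_H\operatorname*{ess\,inf}_{\delta B}u$$
whenever $B$ has radius less than $R_0$ and $u$ is nonnegative on $M$ and harmonic in $B$.

Let $(\mathcal E',\mathcal F)$ be a second such form, with
$$\Lambda^{-1}\mathcal E^c\le \mathcal E'^c\le\Lambda\mathcal E^c,\qquad \Lambda^{-1}J\le J'\le\Lambda J. \tag{1.1}$$

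**Theorem 1.** *If $\mathcal E$ satisfies EHI, then so does $\mathcal E'$, with constants depending only on $\delta$, $C_H$ and $\Lambda$.*

For example, if a symmetric jump kernel $k(x,y)$ on $\mathbb R^d$ satisfies EHI, then so does $a(x,y)k(x,y)$ for every symmetric measurable $a$ bounded between two positive constants.

Call an open set $D$ a *domain* if it lies in a ball of radius less than $R_0$. Call a ball $B$ *admissible in $D$* if $100B\subset D$. Let $G_D$ be the Green operator of $D$ and put $I_D(\alpha,\beta)=\int G_D\alpha\,d\beta$. Primes always refer to $\mathcal E'$.

**Theorem 2.** *Suppose $\mathcal E$ satisfies EHI. Let $B$ be an admissible ball in $D$ of radius $r$. Let $\alpha,\beta$ be measures of finite energy on $\overline B$ whose supports are at distance at least $\varepsilon r$. Then*
$$C^{-1}I_D(\alpha,\beta)\le I'_D(\alpha,\beta)\le C I_D(\alpha,\beta),\qquad C=C(\delta,C_H,\Lambda,\varepsilon).$$

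If $R_0=\infty$ and $\mathcal E$ is transient, letting $D\uparrow M$ shows that the two Green kernels on $M$ are uniformly comparable off the diagonal.

**Corollary 3.** *On an infinite connected graph, let $c(x,y)=c(y,x)\ge0$ be conductances of arbitrary range. Assume that $c(x):=\sum_yc(x,y)\in(0,\infty)$, and that $c(x,y)\ge p_0c(x)$ for some $p_0>0$ and all neighbours $x\sim y$. If the random walk of $c$ satisfies EHI for the graph metric, then so does the random walk of any symmetric $c'$ with $\Lambda^{-1}c\le c'\le\Lambda c$.*

### Previous results

For strongly local forms, stability of EHI was proved by Barlow and Murugan [BM], following a conditional result of Bass [Bas]. Barlow, Chen and Murugan [BCM] removed the regularity hypotheses. The case $J=0$ of Theorem 1 is due to them.

For jump processes, Chen, Kumagai and Wang [CKW1] proved stability under the following assumptions:

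- volume doubling and reverse volume doubling;
- regularity and power scaling of capacities;
- existence of Green functions;
- two-sided pointwise bounds $J(x,y)\asymp 1/\big(m(B(x,d(x,y)))\,\phi(x,d(x,y))\big)$, where $\phi$ is the ratio of volume to capacity.

They also proved stability of the stronger parabolic Harnack inequality [CKW2]. Malmquist [Mal] proved EHI for classes of isotropic unimodal Lévy processes, including bounded perturbations of geometric stable processes within that family. Recent work [Eri, Mur] removes the cutoff Sobolev inequality from known characterizations, in the local and stable-like settings respectively.

Stability of EHI for general jump processes is recorded as open by Kajino and Murugan [KM, §7]. Theorem 1 settles it on geodesic spaces, with none of the assumptions listed above.

Condition (1.1) cannot be weakened to $\mathcal E'\asymp\mathcal E$. The process with independent $\alpha$-stable coordinates fails EHI [BC, §3], although its form is comparable to the isotropic one. Some condition on the metric is also necessary, even for local forms [BCM, §8]. We do not treat general disconnected spaces, which [CKW1] allows, and we do not characterize EHI by functional inequalities.

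### Method

The proof in [BM] changes the measure and the metric to reach a setting with Poincaré and cutoff Sobolev inequalities. Such a setting forces Hölder regularity. With jumps, EHI does not even imply continuity (Section 7), so we proceed differently.

We run a De Giorgi iteration in which level sets are measured by capacity, and we subtract potentials instead of multiplying by cutoffs. One step of the iteration may cross arbitrarily many scales. It ends when the process has a definite chance of leaving the smaller ball without jumping far away. This gives a mean value inequality (Section 4). A logarithmic estimate then compares solutions of the two equations that have the same data (Section 5).

Several ingredients are borrowed. These are Moser's logarithm, the ground state transform, Maz'ya's capacitary inequality, nonlocal tails as in [DKP], the use of Green function symmetry as in [Bar], and balayage as in [BBK]. The grouping of scales is inspired by non-doubling harmonic analysis [Tol].

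## 2. Preliminaries

From now on $\mathcal E$ satisfies EHI. Constants in $\lesssim$ and $\asymp$ depend only on $\delta,C_H,\Lambda$ and on indicated parameters. We use the standard potential theory of [FOT, CF].

The two forms have the same extended space $\mathcal F_e$, the same exceptional sets and the same smooth measures. Elements of $\mathcal F_e$ are taken quasi-continuous. Suprema, infima and inequalities of functions are understood q.e. We write $\mathcal E(u)=\mathcal E(u,u)$, give constants zero energy, and write $|\nu|$ for the mass of $\nu$.

**Calculus.** Let $\Gamma(u)$ be the energy measure of $\mathcal E^c$, with total mass $\mathcal E^c(u)$. It obeys the chain rule and does not charge level sets of $u$ [CF, §4.3]. Letting $s\to\infty$ in
$$\mathcal E^c(\varphi\cos su)+\mathcal E^c(\varphi\sin su)=\mathcal E^c(\varphi)+s^2\int\varphi^2\,d\Gamma(u)$$
shows that $\Lambda^{-1}\Gamma\le\Gamma'\le\Lambda\Gamma$.

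For $f\ge0$ let $Jf$ be the measure $\int f(y)J(\cdot,dy)$. If $a,b\in\mathcal F_e$ are nonnegative and $ab=0$, then
$$\mathcal E(a,b)=-\int a\,d(Jb). \tag{2.1}$$
Let $0\le k\in\mathcal F_e+\mathbb R$, let $\varphi\in\mathcal F_e$ be bounded, and let $k$ be bounded on $\{\varphi\ne0\}$. Expanding both sides gives the ground state identity
$$\mathcal E(k\varphi)=\mathcal E^k(\varphi)+\mathcal E(k,k\varphi^2), \tag{2.2}$$
where
$$\mathcal E^k(\varphi)=\int k^2\,d\Gamma(\varphi)+\frac12\iint k(x)k(y)(\varphi(x)-\varphi(y))^2J(dx,dy).$$

**Exit distributions.** The indicator of an invariant set has a harmonic version, so EHI and connectedness make $\mathcal E$ irreducible. Hence the part of $\mathcal E$ on a domain $U$ is transient [BCM, Proposition 2.1], and by (1.1) so is that of $\mathcal E'$. Thus
$$\mathcal F_U=\{v\in\mathcal F_e:v=0\text{ off }U\}$$
is a Hilbert space for either form. Since $m(U)<\infty$, both processes leave $U$ almost surely.

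Put $H_Uf(x)=\mathbb E^xf(X_{\tau_U})$. For $f\in\mathcal F_e$, the function $f-H_Uf$ is the $\mathcal E$-orthogonal projection of $f$ onto $\mathcal F_U$. If $U\subset O$ and $f\ge0$ vanishes on $O$, then $H_Uf\le H_Of$. Chaining EHI along geodesics and using monotone convergence gives
$$\sup_{B/2}H_Uf\lesssim\inf_{B/2}H_Uf\qquad(B\subset U,\ f\ge0). \tag{H}$$
We write $T_Bf=\sup_{B/2}H_Bf$.

**Potentials.** If $I_D(\nu):=I_D(\nu,\nu)<\infty$, then $G_D\nu\in\mathcal F_D$ and $\mathcal E(G_D\nu,v)=\int v\,d\nu$ for $v\in\mathcal F_D$. For $U\subset D$ we have $G_D\nu=G_U\nu+H_UG_D\nu$, and the last term is again a potential on $D$. By the maximum principle, a bound for $G_D\nu$ on a set carrying $\nu$ holds q.e. An inequality holds q.e. if it holds almost everywhere for every measure of finite energy.

The Lévy system formula gives, for $f\ge0$ vanishing on $U$,
$$G_U(Jf)\le H_Uf\ \text{ on }U,\quad\text{with equality if $f=0$ on }\overline U. \tag{2.3}$$

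**Obstacles.** For $\varphi\ge0$ put
$$N_D(\varphi)=\inf\{\mathcal E(v)^{1/2}:v\in\mathcal F_D,\ v\ge\varphi\},\qquad \operatorname{Cap}_D(F)=N_D(1_F)^2 .$$
Both are subadditive. By weak compactness, $N_D$ is continuous along increasing sequences. By Cauchy–Schwarz,
$$\int\varphi\,d\nu\le N_D(\varphi)\,I_D(\nu)^{1/2}. \tag{2.4}$$
If $N_D(\varphi)<\infty$, the minimizer is a potential $\psi=G_D\nu$. We use two cases.

- For $\varphi=1_F$ with $F\Subset D$, it is the equilibrium potential $e_F\le1_D$. Its measure is carried by $\overline F$ and has mass $\operatorname{Cap}_D(F)$.
- For $\varphi=w1_K$ with $K\subset D$ compact and $0\le w\in\mathcal F_e+\mathbb R$, the measure $\nu$ is carried by $K\cap\{w>0\}$, and $N_D(\varphi)^2=I_D(\nu)=\int w\,d\nu$. Indeed, comparison with $\psi\wedge w$ gives $\psi=w$ $\nu$-a.e.

Finally,
$$\sum_{j\in\mathbb Z}4^j\operatorname{Cap}_D(\varphi>2^j)\le4N_D(\varphi)^2, \tag{2.5}$$
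because the truncations $(\psi-2^{j-1})_+\wedge2^{j-1}$ have nonnegative mutual energies and sum to $\psi$.

## 3. The size of the Green kernel on a ball

**Lemma 3.1.** *Let $B=B(x,r)$ be admissible in $D$. There is $g=g_D(B)\in[0,\infty)$ with the following properties for all $\varepsilon\in(0,1]$. All measures have finite energy.*

*(a) If $\alpha,\beta$ are carried by subsets of $4B$ at distance at least $\varepsilon r$, then $I_D(\alpha,\beta)\asymp_\varepsilon g|\alpha||\beta|$. Equivalently, $G_D\alpha\asymp_\varepsilon g|\alpha|$ on the second subset.*

*(b) We have $g\operatorname{Cap}_D(\overline B)\lesssim1$. If a ball $Q$ has centre in $\overline B$ and radius in $[\varepsilon r,r/2]$, then $g_D(Q)\asymp_\varepsilon g$.*

*(c) Let $K\subset\overline B$, and let $U\subset D$ be open and contain the $\varepsilon r$-neighbourhood of $K$. For $\nu$ carried by $K$ and $0\le\varphi\in\mathcal F_D$,*
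$$I_D(\nu)-I_U(\nu)=\mathcal E(H_UG_D\nu)\lesssim_\varepsilon g|\nu|^2,\qquad \sup_KH_U\varphi\lesssim_\varepsilon(g\,\mathcal E(\varphi))^{1/2}.$$

*(d) If $100B\subset D_1\subset D$ and $0\le w\in\mathcal F_e+\mathbb R$, then*
$$g_{D_1}(B)N_{D_1}(w1_{\overline B})^2\lesssim g\,N_D(w1_{\overline B})^2.$$

*Proof.* (a) Let $\rho=\varepsilon r$. For $a\in 20B$ choose a probability measure $\alpha_a$ of finite energy on $B(a,\rho/100)$, and put $i(a,b)=I_D(\alpha_a,\alpha_b)$. If $d(a,b)\ge\rho/4$, then by (H) a different choice of $\alpha_a$, or a displacement of $a$ by at most $\rho/20$, changes $i(a,b)$ by a bounded factor. So, at the cost of a factor $C_\varepsilon$, either point may travel along a geodesic of length at most $12r$ that stays at distance at least $\rho/4$ from the other point.

We claim that $i(a,b)\asymp_\varepsilon i(a,c)$ if $a,b,c\in\overline{6B}$ and $d(a,b),d(a,c)\ge\rho$. Moving $b$ and $c$ towards $a$, we may assume that both distances equal $\rho$. If $d(b,c)\le\rho/2$, move $b$ to $c$. Otherwise, the point at distance $s$ from $a$ on a geodesic $[a,c]$ has distance from $b$ at least
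$$\max\{\rho-s,\ d(b,c)-(\rho-s)\}\ge\rho/4.$$
Hence $i(a,b)\asymp_\varepsilon i(c,b)$. Likewise $i(a,c)\asymp_\varepsilon i(b,c)$, and the claim follows from the symmetry of $i$.

Take $p$ with $d(x,p)=6r$. For two $\rho$-separated pairs in $4B$, the claim gives
$$i(a,b)\asymp_\varepsilon i(a,p)\asymp_\varepsilon i(a_1,p)\asymp_\varepsilon i(a_1,b_1).$$
Let $g$ be the mutual energy of one fixed pair of $r$-separated probability measures in $4B$. Splitting measures into pieces of small diameter proves (a).

(b) Apply (a) to the potential $e_{\overline B}\le1$ near a point at distance $3r$ from $x$. For the second statement, apply (a) to two separated measures in $Q$.

(c) We show that $H_UG_D\nu\lesssim_\varepsilon g|\nu|$ on $K$. By linearity we may assume that the support of $\nu$ has diameter less than $\rho/20$. For $y\in K$, the ball $B(y,\rho/2)$ contains a small ball at distance at least $\rho/10$ from that support. There $H_UG_D\nu\le G_D\nu\lesssim_\varepsilon g|\nu|$, and (H) extends this bound to $B(y,\rho/2)$. Integrating against $\nu$ gives the first estimate. The second follows from
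$$\int H_U\varphi\,d\nu=\mathcal E(\varphi,H_UG_D\nu)\lesssim_\varepsilon(g\,\mathcal E(\varphi))^{1/2}|\nu|.$$

(d) We may assume that $w$ is bounded. Put $g_1=g_{D_1}(B)$. Since $I_{D_1}\le I_D$, we have $g_1\lesssim g$. Let $\nu$ be the optimal measure for $N_1=N_{D_1}(w1_{\overline B})$. By (2.4) and (b), $g_1|\nu|^2\lesssim I_{D_1}(\nu)=N_1^2$. By (c), $g_1I_D(\nu)\lesssim gN_1^2$. Now use $N_1^2=\int w\,d\nu\le N_D(w1_{\overline B})I_D(\nu)^{1/2}$. ∎

## 4. A mean value inequality

Let $\Omega$ be a ball, let $w\in\mathcal F_e+\mathbb R$, and let $f\ge0$ vanish on $\Omega$. We call $w$ a *subsolution in $\Omega$ with exterior data $f$* if
$$\mathcal E(v)\le\Lambda_1\Big(\mathcal E(\psi)+\int v\,dJ\big[(w-t-\psi)_+1_{\Omega\setminus V}+f\big]\Big) \tag{DG}$$
whenever $t\ge0$, $n>0$, $0\le\psi\in\mathcal F_e$, $V\Subset\Omega$ is Borel, and
$$v=1_V\big((w-t-\psi)_+\wedge n\big)$$
is a quasi-continuous element of $\mathcal F$. In this section constants may also depend on $\Lambda_1$.

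**Proposition 4.1.** *Let $\Omega$ be admissible in $D_0$, and let $w$ be such a subsolution. If $0\le\varphi\in\mathcal F_{D_0}$ and $w\le\varphi$ on $\Omega$, then*
$$\sup_{\Omega/4}w\lesssim T_\Omega f+\big(g_{D_0}(\Omega)\,\mathcal E(\varphi)\big)^{1/2}.$$

Put $W_t=(w-t)_+1_\Omega+f$. For a ball $B$ admissible in $D$ with $\overline B\subset\Omega$, define
$$\Phi_D(B,t)=T_BW_t+g_D(B)^{1/2}N_D(W_t1_{\overline B}).$$
When $D=100B$ we write this as $\Phi(B,t)=T_BW_t+\|W_t\|_B$. Splitting $W_t$ into its parts inside and outside $B$, Lemma 3.1(b),(c) gives
$$\Phi_D(B/2,t)\lesssim\Phi_D(B,t). \tag{4.1}$$
In the next three lemmas we omit the subscript $D$ from $N$, $\operatorname{Cap}$, $G$ and $I$.

**Lemma 4.2.** *Let $V\Subset U\Subset\Omega\cap D$ be open, and let $S\subset\Omega\cap D$ be a compact set containing $U\setminus V$. Put $W=W_t$, $F=\{W>0\}\cap V$ and $\lambda=\sup_VH_UW$. If $\lambda<\infty$ and $H_Ue_F\le1/2$ on $V$, then*
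$$N(W1_{V\cup S})^2\lesssim N(W1_S)^2+\lambda^2\operatorname{Cap}(F).$$

*Proof.* The function $2(e_F-H_Ue_F)\in\mathcal F_U$ shows that $\operatorname{Cap}_U(F)\le4\operatorname{Cap}(F)$. Let $\mu=1_F\,J(W1_{U^c})$. By (2.3) and (2.4),
$$I_U(\mu)\le\lambda|\mu|\le\lambda\operatorname{Cap}_U(F)^{1/2}I_U(\mu)^{1/2}.$$
Applying this first to truncations of $W$, for which $\mu$ is finite, we obtain $I_U(\mu)\le4\lambda^2\operatorname{Cap}(F)$.

Let $\psi$ be the minimizer for $W1_S$. Then $(w-t-\psi)_+$ vanishes on $U\setminus V$. So in the definition of $v$ we may replace $1_V$ by a function in $\mathcal F\cap C_c(U)$ equal to $1$ on $V$, and therefore $v\in\mathcal F_U$. By (DG),
$$\mathcal E(v)\lesssim\mathcal E(\psi)+\int v\,d\mu\le\mathcal E(\psi)+\mathcal E(v)^{1/2}I_U(\mu)^{1/2}.$$
Since $W\wedge n\le v+\psi$ on $V\cup S$, the lemma follows on letting $n\to\infty$. ∎

**Lemma 4.3.** *Let $B$ have radius $r$ and $\Phi_D(B,t)<\infty$. Let $K$ be a compact set whose closed $r/16$-neighbourhood $K^+$ lies in $B/2$. For every $\kappa>0$,*
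$$N(W_t1_K)^2\le\kappa N(W_t1_{K^+})^2+C_\kappa\Phi_D(B,t)^2\operatorname{Cap}(\{W_t>0\}\cap K^+).$$

*Proof.* Write $W=W_t$, $g=g_D(B)$ and $F=\{W>0\}\cap K^+$. Fix an integer $n$, and let $c_n>0$ be a small constant. If $g\operatorname{Cap}(F)\ge c_n$, the claim is immediate, because $gN(W1_K)^2\le\Phi_D(B,t)^2$. So assume $g\operatorname{Cap}(F)<c_n$.

Put $\rho=r/(32n+16)$ and
$$S_i=\{2i\rho\le d(\cdot,K)\le(2i+1)\rho\},\qquad 1\le i\le n.$$
Let $\nu_i$ be the optimal measure for $N_i=N(W1_{S_i})$, and let $\nu=\sum\nu_i$. By (2.4), $|\nu_i|^2\le N_i^2\operatorname{Cap}(F)$. The layers $S_i$ are $\rho$-separated. So, if $c_n$ is small, Lemma 3.1(a) gives
$$I(\nu)\le\sum N_i^2+C_ng|\nu|^2\le2\sum N_i^2.$$
On the other hand, $\sum N_i^2=\int W\,d\nu\le N(W1_{K^+})I(\nu)^{1/2}$. Hence $N_i^2\le\frac2nN(W1_{K^+})^2$ for some $i$.

Apply Lemma 4.2 with $S=S_i$, $V=\{d(\cdot,K)<2i\rho\}$ and $U=\{d(\cdot,K)<(2i+1)\rho\}$. If $c_n$ is small, Lemma 3.1(c) verifies the hypothesis on the equilibrium potential. Applied to the minimizer for $W1_{\overline B}$, it also gives
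$$\lambda\le T_BW+\sup_VH_U(W1_B)\lesssim_n\Phi_D(B,t).$$
The constant in Lemma 4.2 does not depend on $n$, so it suffices to take $n$ large. ∎

The next lemma is one step of the iteration. Its constants do not depend on the number $l$ of scales crossed.

**Lemma 4.4.** *There is a constant $\eta\in(0,1/2)$ with the following property. Let $\overline B\subset\Omega$, let $D=100B$ be a domain, and put $B_k=2^{-k}B$. Let $l\ge0$ satisfy $T_{B_k}1_D\le\eta$ for $0\le k<l$. Let $0<Z<\infty$ satisfy $\Phi(B,t)\le Z$.*

*Then $T_{B_l}W_t\lesssim Z$. Moreover, for each $\kappa>0$ there is $C_\kappa$ such that $t^*=t+C_\kappa Z$ satisfies*
$$T_{B_k}(W_{t^*}1_{B_2})\le\kappa Z\quad(2\le k\le l+10),\qquad \|W_{t^*}\|_{B_{l+8}}\le\kappa Z.$$

*Proof.* Put $A_k=\overline{B_k}\setminus B_{k+1}$ and $g_k=g_D(B_k)$, so that $g_k\asymp g_{k+1}$. Define
$$a_k(t)=g_kN(W_t1_{\overline{B_k}})^2,\qquad b_k(t)=g_kN(W_t1_{A_k})^2,\qquad \pi_k=g_k\operatorname{Cap}(A_k),$$
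and $\Phi_k=\Phi_D(B_k,t)$.

*Step 1: tails.* For $F\subset A_i$ with $i<k$, Lemma 3.1(a) gives $H_{B_k}1_F\le e_F\lesssim g_i\operatorname{Cap}(F)$ on $B_{k+1}$. By (2.5), $T_{B_k}(W_t^21_{A_i})\lesssim b_i(t)$. Jensen's inequality now gives, at every level $t$,
$$\big(T_{B_k}(W_t1_{B_j})\big)^2\lesssim\sum_{i=j}^{k-1}b_i(t). \tag{4.2}$$

*Step 2: the sum $\pi=\sum_{k\le l-2}\pi_k$ satisfies $\pi\lesssim\eta$.* We may assume $l\ge2$. Let $\nu_k$ be the equilibrium measure of $A_k$, and put $\nu^{(j)}=\sum_{k=j}^{l-2}\nu_k$. We always have $G\nu_i\le1$, and $G\nu_i\lesssim\pi_i$ on $A_k$ if $i\le k-2$. Hence
$$I(\nu^{(j)})\le2\sum_{j\le i\le k\le l-2}\int G\nu_i\,d\nu_k\lesssim(1+\pi)|\nu^{(j)}|.$$
By (2.4), $|\nu^{(j)}|\lesssim(1+\pi)\operatorname{Cap}(\overline{B_j})$. So on $A_k$,
$$G\nu^{(k+2)}\lesssim g_k|\nu^{(k+2)}|\lesssim1+\pi.$$
It follows that $G\nu^{(0)}\lesssim1+\pi$ on each $A_k$ with $k\le l-2$, and hence everywhere by the maximum principle. Since $\nu^{(0)}$ does not charge $B_{l-1}$, on $B_l$ we have
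$$\pi\asymp G\nu^{(0)}=H_{B_{l-1}}G\nu^{(0)}\lesssim(1+\pi)T_{B_{l-1}}1_D\le(1+\pi)\eta.$$
This proves the claim when $\eta$ is small.

*Step 3: a bound at level $t$.* For $k<l$, Lemma 4.2 applies with $U=B_k$, $V=B_{k+1}$ and $S=A_k$, since $e_F\le1_D$. It gives $a_k(t)\lesssim b_k(t)+(T_{B_k}W_t)^2$. Also $T_{B_k}W_t\le T_BW_t+T_{B_k}(W_t1_B)$. By (4.2),
$$\Phi_k^2\lesssim Z^2+\sum_{i\le k}b_i(t)\qquad(k<l).$$
Put $\Sigma=\sum_{k=2}^{l-3}b_k(t)$ and $\Phi_*=\max_{k\le l+10}\Phi_k$. Both are finite by (4.1). Using (4.1) for the boundedly many indices at either end, we get
$$\Phi_*^2\lesssim Z^2+\Sigma. \tag{4.3}$$
Apply Lemma 4.3 to $K=A_k$ in the ball $B_{k-2}$. For $2\le k\le l+9$, $s\ge0$ and $\gamma>0$, it gives
$$b_k(t+s)\le\sum_{|i-k|\le1}\Big(\gamma\, b_i(t)+C_\gamma\Phi_*^2\,g_i\operatorname{Cap}(\{W_t>s\}\cap A_i)\Big). \tag{4.4}$$
Take $s=0$ and sum over $2\le k\le l-3$. By Step 2,
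$$\Sigma\le3\gamma\Sigma+(2\gamma+C_\gamma\eta)\Phi_*^2.$$
Choose first $\gamma$ and then $\eta$ small. By (4.3), $\Sigma\le\frac12(Z^2+\Sigma)$. This fixes $\eta$, and gives
$$\Phi_*^2+\sum_{k\le l+10}b_k(t)\lesssim Z^2.$$
In particular $T_{B_l}W_t\lesssim Z$.

*Step 4: raising the level.* We have $g_i\operatorname{Cap}(\{W_t>s\}\cap A_i)\le b_i(t)/s^2$. Sum (4.4) again, with a new $\gamma$. Apply Lemma 4.3 in the same way to $K=\overline{B_{l+8}}$ in $B_{l+6}$. The result is
$$a_{l+8}(t+s)+\sum_{k=2}^{l+9}b_k(t+s)\lesssim\gamma Z^2+C_\gamma Z^4/s^2.$$
Choose $\gamma$ small and then $s/Z$ large. The conclusions follow from (4.2) and Lemma 3.1(d). ∎

*Proof of Proposition 4.1.* Let $Y$ be any number larger than the right-hand side of the asserted inequality. Fix $x\in\Omega/4$. We first prove:

$(*)$ There are arbitrarily small balls $Q$ centred at $x$ with $T_QW_0\lesssim Y$.

Let $B^0$ have centre $x$ and a quarter of the radius of $\Omega$. By Lemma 3.1, $\Phi(B^0,0)\lesssim Y$. Given $B^n$, let $l_n$ be the least $l\ge0$ with $T_{2^{-l}B^n}1_{100B^n}>\eta$, and put $B^{n+1}=2^{-l_n-8}B^n$. If there is no such $l$, the construction stops.

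By construction $100B^{n+1}\subset B^n/2$. By (H), on $B^{n+1}$,
$$H_{B^{n+1}}1_{100B^n}\ge H_{2^{-l_n}B^n}1_{100B^n}\ge c\eta .$$
If $\zeta\ge0$ vanishes on $B^j$, the strong Markov property therefore gives, on $B^{j+2}$,
$$H_{B^j}\zeta=H_{B^{j+2}}H_{B^j}\zeta\ge H_{B^{j+2}}\zeta+c\eta\inf_{B^j/2}H_{B^j}\zeta .$$
By (H), $T_{B^{j+2}}\zeta\le\theta^2T_{B^j}\zeta$ for a constant $\theta\in(0,1)$. Since $B^{j+1}\subset B^j/4$, it follows that
$$T_{B^n}\zeta\le\theta^{n-j-2}\,T_{B^j/4}\zeta\qquad\text{if $n>j$ and $\zeta=0$ on }B^j/4. \tag{4.5}$$

Put $Z_n=C_1Y\theta^{n/2}$, $t_0=0$ and $t_{n+1}=t_n+C_\kappa Z_n$, with $C_\kappa$ from Lemma 4.4. We claim that $\Phi(B^n,t_n)\le Z_n$ if $C_1$ is large and $\kappa$ is small. This holds for $n=0$. Suppose it holds for all indices below $n$. We have
$$W_{t_n}\le W_01_{(B^0/4)^c}+\sum_{i=0}^{n-2}W_{t_{i+1}}1_{(B^i/4)\setminus(B^{i+1}/4)}+W_{t_n}1_{B^{n-1}/4}.$$
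By (4.1), (4.5) and Lemma 4.4,
$$\Phi(B^n,t_n)\le C\theta^nY+C\kappa\sum_{i<n}\theta^{n-i}Z_i,$$
with $C$ independent of $\kappa$ and $C_1$. For suitable $C_1$ and $\kappa$ this is at most $Z_n$, which proves the claim.

Now $t_n\lesssim Y$ and $W_0\le W_{t_n}+t_n$. If the construction never stops, the balls $B^n$ give $(*)$. If it stops at $B^n$, the first assertion of Lemma 4.4 holds for every $l$, and again gives $(*)$.

It remains to pass to a pointwise bound. By $(*)$ and Lindelöf's theorem, for q.e. $y\in\Omega/4$ there are balls $Q_j\ni y$ with radii tending to $0$ and $H_{Q_j}W_0(y)\lesssim Y$. Let $S=\inf\{s:X_s\ne X_0\}$.

If $S=0$ $\mathbb P^y$-a.s., then $\tau_{Q_j}\to0$. Right continuity of $w(X_s)$ and Fatou's lemma give $w(y)\lesssim Y$.

Otherwise $y$ is a holding point. Then $S$ is exponential with some rate $q(y)\in(0,\infty)$, and $X_S\neq y$ is independent of $S$. Almost surely $\tau_{Q_j}=S$ for large $j$, so Fatou's lemma gives
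$$\mathbb E^yW_0(X_S)\lesssim Y. \tag{4.6}$$

Let $A\subset\Omega/4$ be a compact set of holding points with $q\le n$ on $A$ and $\operatorname{diam}A<\rho$. Any nonnegative $v\in L^2$ vanishing off $A$ satisfies $P_sv\ge e^{-ns}v$, where $P_s$ is the semigroup. Hence $v\in\mathcal F$. It is also quasi-continuous, because sets of holding points are finely open and so are exceptional when $m$-null. For $0\le\chi\in\mathcal F\cap C_c(M\setminus A)$, (2.1) gives
$$(J\chi)(A)=\lim_{s\to0}\frac1s\int_AP_s\chi\,dm=\int_Aq(y)\,\mathbb E^y\chi(X_S)\,m(dy).$$
Thus $J(dy,dz)=q(y)\mathbb P^y(X_S\in dz)\,m(dy)$ on the holding points $y$.

Apply (DG) with $t=0$, $\psi=0$ and $V=A$. With (4.6), it gives for $v=1_A(w_+\wedge n)$
$$\int_Av^2q\;\mathbb P^y\big(d(y,X_S)>\rho\big)\,m(dy)\le\mathcal E(v)\lesssim Y\int_Avq\,dm.$$
Since $A$ is arbitrary, $(w_+(y)\wedge n)\,\mathbb P^y(d(y,X_S)>\rho)\lesssim Y$ for almost every holding point $y\in\Omega/4$ with $q(y)\le n$. Let $\rho\to0$ and $n\to\infty$. Then $w\lesssim Y$ almost everywhere on $\Omega/4$, and hence q.e. ∎

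## 5. Comparing solutions with the same data

Say that a measure $\mu$ has *exterior source $f$ on $B$* if $f\ge0$ vanishes on $\overline B$ and $\Lambda^{-1}Jf\le\mu\le\Lambda Jf$ on $B$. Suppose in addition that $0\le h\in\mathcal F_e$ and $\mathcal E(h,v)=\int v\,d\mu$ for $v\in\mathcal F_B$. Then (2.3) and (H) give
$$h=H_Bh+G_B\mu\asymp H_B(h+f)\ \text{ on }B,\qquad \sup_{B/2}h\lesssim\inf_{B/2}h. \tag{5.1}$$

**Proposition 5.1.** *Let $B$ be admissible in $D$, and let $U$ be open with $B\subset U\subset D$. Let $h,u\in\mathcal F_D$ be nonnegative, with $h$ bounded and $h-u\in\mathcal F_U$. Suppose that*
$$\mathcal E(h,v)=\mathcal E'(u,v)=\int v\,d\mu\qquad(v\in\mathcal F_U),$$
*where $\mu\ge0$ has an exterior source $f$ on $B$. Put $\sigma=\sup_{B/2}h$ and $\Theta=(g_D(B)\mathcal E(h))^{1/2}$. Then $\mathcal E(u)\asymp\mathcal E(h)$, and*
$$c\,\sigma\exp(-C\Theta/\sigma)\le u\le C(\sigma+\Theta)\quad\text{on }B/8.$$
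*The lower bound is read as $0$ if $\sigma=0$.*

*Proof.* Testing with $h-u$ gives $\mathcal E'(h-u)=(\mathcal E'-\mathcal E)(h,h-u)$. Hence $\mathcal E(h-u)\lesssim\mathcal E(h)$. In the same way $\mathcal E(h-u)\lesssim\mathcal E(u)$, so $\mathcal E(u)\asymp\mathcal E(h)$.

Put $\Omega=B/2$. For $O=M$ or $O=\Omega$, let $\mathcal E'_O$ be $\mathcal E'$ with the jump integral restricted to $O\times O$. If $z\in\mathcal F_e+\mathbb R$, $V\Subset\Omega$ and $v=1_V(z_+\wedge n)\in\mathcal F$, then
$$\mathcal E'_O(v)\le\mathcal E'_O(z,v)+\int v\,dJ'(z_+1_{O\setminus V}).$$
For the jump part this is a pointwise inequality. For the local part, $\Gamma'(v)$ is carried by $\{0<v<n\}$, where $z=v$, so $\Gamma'(z,v)=\Gamma'(v)$. Taking $z=w-t-\psi$ and applying Cauchy–Schwarz to $\mathcal E'_O(\psi,v)$, we get
$$\tfrac12\mathcal E'_O(v)\le\mathcal E'_O(w,v)+\tfrac12\mathcal E'(\psi)+\int v\,dJ'(z_+1_{O\setminus V}). \tag{5.2}$$

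*Upper bound.* By (5.2) with $O=M$, the function $u$ is a subsolution in $\Omega$ with exterior data $f+u1_{\Omega^c}$. We have $T_\Omega f\lesssim\sigma$ by (5.1), and $T_\Omega u\lesssim\Theta$ by Lemma 3.1(c). Proposition 4.1 with $\varphi=u$ gives the upper bound.

*A logarithmic energy estimate.* Normalize so that $\sigma=1$. For $0<\varepsilon\le1$ put
$$h_\varepsilon=h+\varepsilon,\qquad u_\varepsilon=u+\varepsilon,\qquad p=\max\{1,h_\varepsilon/u_\varepsilon\},\qquad L=h_\varepsilon\log p.$$
The functions $p-1=(h-u)_+/u_\varepsilon$, $\log p$ and $L$ are bounded elements of $\mathcal F_U$. We have $h_\varepsilon\le pu_\varepsilon$, and $ab(\log a-\log b)^2\le(a-b)^2$ for $a,b>0$. Using (2.2) once for each form,
$$\begin{aligned}
\mathcal E(L)&=\mathcal E^{h_\varepsilon}(\log p)+\int h_\varepsilon\log^2p\,d\mu\\
&\le\Lambda\Big(\mathcal E'^{\,u_\varepsilon}(p-1)+\int u_\varepsilon(p-1)^2\,d\mu\Big)
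=\Lambda\,\mathcal E'\big((h-u)_+\big)\lesssim\mathcal E(h).
\end{aligned} \tag{5.3}$$

*Lower bound.* We show that $w=-\log u_\varepsilon$ is a subsolution in $\Omega$ with exterior data $(1+L)1_{\Omega^c}$, uniformly in $\varepsilon$. Let $v$ be as in (DG), and test the equation for $u$ with $v/u_\varepsilon$. The chain rule and the inequality $1-e^s\le-s$ give
$$\int ve^w\,d\mu\le-\mathcal E'_\Omega(w,v)+\iint_{\Omega\times\Omega^c}v(x)\big(1-u_\varepsilon(y)e^{w(x)}\big)\,J'(dx,dy).$$
On $\{v>0\}$ we have $e^w\ge w\ge v$. The inequality $ae^s\ge bs-b\log(b/a)$ for $a,b>0$ gives
$$u_\varepsilon(y)e^{w(x)}\ge h_\varepsilon(y)w(x)-L(y).$$
With $\xi=\mu+J'(h_\varepsilon1_{\Omega^c})$, we conclude that
$$\mathcal E'_\Omega(w,v)+\int v^2\,d\xi\le\int v\,dJ'\big((1+L)1_{\Omega^c}\big). \tag{5.4}$$

By (5.1), $h_\varepsilon\asymp1$ on $\Omega$. So (2.2) yields
$$\int v^2\,d(J1_{\Omega^c})\lesssim\mathcal E(h_\varepsilon v)=\mathcal E^{h_\varepsilon}(v)+\int h_\varepsilon v^2\,d\mu\lesssim\mathcal E'_\Omega(v)+\int v^2\,d\xi .$$
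Therefore $\mathcal E(v)\lesssim\mathcal E'_\Omega(v)+\int v^2\,d\xi$. Together with (5.4) and (5.2) for $O=\Omega$, this proves (DG).

By (5.3) and Lemma 3.1(c), $T_\Omega(1+L)\lesssim1+\Theta$. On $\Omega$ we have
$$w\le\log p-\log h_\varepsilon\le\varphi:=C(L+e_{\overline\Omega}).$$
By (5.3) and Lemma 3.1(b), $g_D(\Omega)\mathcal E(\varphi)\lesssim1+\Theta^2$. Proposition 4.1 gives $w\lesssim1+\Theta$ on $B/8$. Let $\varepsilon\to0$. ∎

## 6. Proofs of the theorems

We omit the subscript $D$ and put $g=g_D(B)$.

*Proof of Theorem 2.* Constants may depend on $\varepsilon\le1$. Take $x,y\in\overline B$ with $d(x,y)\ge\varepsilon r$, and put $P=B(x,\varepsilon r/4)$ and $Q=B(y,\varepsilon r/4)$. These balls are admissible, and $g_D(P)\asymp g_D(Q)\asymp g$.

By the maximum principle, every measure of finite energy is a countable sum of measures with small support and bounded $\mathcal E'$-potential. In view of Lemma 3.1(a), it therefore suffices to prove the following: if $\alpha$ is a probability measure on $P/8$ and $k=G'\alpha$ is bounded, then $k\asymp g$ on $Q/8$.

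*Step 1.* Choose a probability measure $\beta$ on $Q/8$ with $G\beta$ bounded. Put $h=H_QG\beta=G\beta-G_Q\beta$. This is a bounded potential $G\omega$. By (2.1), $\omega$ has exterior source $G_Q\beta$ on $P$. By Lemma 3.1, $h\asymp g$ on $P$ and $\mathcal E(h)\lesssim g$.

Proposition 5.1, with the ball $P$ and $U=D$, gives $G'\omega\asymp g$ on $P/8$. Hence
$$\int H_Qk\,d\beta=\mathcal E(h,k)=\int k\,d\omega=\int G'\omega\,d\alpha\asymp g.$$
By (H), $H_Qk\asymp g$ on $Q/2$.

*Step 2.* Write $k=u+f$, where $u=H'_Pk$ and $f=G'_P\alpha$. Apply Proposition 5.1 with the ball $P$, $U=P$, $\mu=0$ and $h=H_Pu$. With Lemma 3.1(c), it gives $u\lesssim(g\,\mathcal E(u))^{1/2}$ on $P/8$. Since $\mathcal E'(u)=\int u\,d\alpha$, it follows that $\mathcal E(u)\lesssim g$.

*Step 3.* By (2.1), $\mathcal E'(u,v)=\int v\,d\mu$ for $v\in\mathcal F_Q$, where now $\mu=J'f$. Put $h=H_Qu+G_Q\mu$. By (5.1), $h\asymp H_Qk$ on $Q$. So $h$ is bounded, and $h\asymp g$ on $Q/2$ by Step 1.

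Apply Proposition 5.1 with the ball $Q$ and $U=Q$. By Step 2, $\mathcal E(h)\asymp\mathcal E(u)\lesssim g$, so $\Theta\lesssim g$. We conclude that $k=u\asymp g$ on $Q/8$. ∎

*Proof of Theorem 1.* Let $D=100B$ have radius less than $R_0$. First consider $u=H'_D\chi$ with $0\le\chi\in\mathcal F\cap C_c(M)$. We show that
$$\sup_{B/32}u\lesssim\inf_{B/32}u. \tag{6.1}$$

Let $\psi=G'\nu$ be the $\mathcal E'$-minimizer for the obstacle $u1_{\overline B}$, and put $z=(\psi-u)_+\in\mathcal F_D$. The function $\psi-z$ is a competitor, so $\mathcal E'(\psi,z)\le0$. Also $\mathcal E'(u,z)=0$. Hence $\mathcal E'(z)\le\mathcal E'(\psi-u,z)\le0$, and $z=0$.

Thus $f=u-\psi$ is nonnegative and vanishes on $\overline B$. By (2.1), $\nu=J'f$ on $B$. By (5.1), $G\nu\asymp\sigma:=\sup_{B/2}G\nu$ on $B/2$.

Split $\nu=\nu_0+\nu_1$ with $\nu_0=1_{B/4}\nu$. By Theorem 2 and Lemma 3.1(a),
$$G'\nu_1\asymp G\nu_1\asymp g|\nu_1|\quad\text{on }B/8. \tag{6.2}$$
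Therefore $\sigma\asymp\sigma_0+g|\nu_1|$, where $\sigma_0=\sup_{B/8}G\nu_0$.

The maximum principle gives $G\nu_0\le\sigma$. Lemma 3.1(a), applied on $\frac12B\setminus\frac13B$, gives $g|\nu_0|\lesssim\sigma$. Hence $g\,\mathcal E(G\nu_0)\lesssim\sigma^2$. The measure $\nu_0$ has exterior source $f$ on $B/4$. So Proposition 5.1, with this ball and $U=D$, yields
$$c\,\sigma_0\exp(-C\sigma/\sigma_0)\le G'\nu_0\le C\sigma\quad\text{on }B/32. \tag{6.3}$$

On $B/32$ we have $u=G'\nu_0+G'\nu_1\lesssim\sigma$. If $\sigma_0\ge g|\nu_1|$, then $\sigma_0\asymp\sigma$ and (6.3) gives $u\gtrsim\sigma$. Otherwise (6.2) gives $u\gtrsim\sigma$. This proves (6.1).

Now let $A_1,A_2\subset B/32$ have positive measure. By (6.1) and regularity, the two exit distributions of $X'$ from $D$, started from the normalized restrictions of $m$ to $A_1$ and to $A_2$, are comparable. So (6.1) holds, with essential bounds, for $H'_D\chi$ with any nearly Borel $\chi\ge0$.

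Finally, a nonnegative function $u$ that is $\mathcal E'$-harmonic in $200B$ satisfies $u=H'_Du$. This proves EHI for $\mathcal E'$, with ratio of radii $1/6400$. ∎

## 7. Graphs, and an example

*Proof of Corollary 3.* Replace each edge $\{x,y\}$ by a unit interval carrying $c(x,y)$ times Lebesgue measure. Degrees are at most $1/p_0$, so this gives a complete, locally compact geodesic space $(M,m)$. On $H^1(M,m)$ put
$$\mathcal E(u)=\int|u'|^2\,dm+\frac12\sum_{x\not\sim y}c(x,y)(u(x)-u(y))^2 .$$
The condition involving $p_0$ bounds the sum by a multiple of $\|u\|_{H^1}^2$. So $\mathcal E$ is a regular Dirichlet form. Its harmonic functions are affine on edges, and at vertices they satisfy
$$\sum_{y\sim x}c(x,y)\,\partial_{xy}u(x)=\sum_{y\not\sim x}c(x,y)(u(x)-u(y)),$$
where $\partial_{xy}$ is the outgoing slope.

Let $u\ge0$ be harmonic in $B(x,\rho)$, where $x$ is a vertex and $\rho\le1$. Each slope at $x$ is at least $-u(x)/\rho$, and the right-hand side above is at most $c(x)u(x)$. So all slopes at $x$ are $O(u(x)/\rho)$. This gives EHI on balls of bounded radius.

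On large balls, restriction to vertices and affine interpolation identify the two notions of harmonicity, up to a bounded change of radius. Thus EHI for $c$ is equivalent to EHI for $\mathcal E$. The same holds for $c'$, and Theorem 1 applies. ∎

**Example.** Chen, Kumagai and Wang [CKW1] suspected that EHI does not imply Hölder regularity. A simple example confirms this. On $\mathbb R$ with Lebesgue measure, let $\mathcal E^c=0$ and $J=\gamma\otimes\gamma$, where $\gamma$ is the standard Gaussian measure. A function $u$ that is harmonic in an interval equals $\int u\,d\gamma$ there, so EHI holds. By Theorem 1 it also holds for $J'=(1+1_{\{xy>0\}})J$.

The bounded function $H'_{(-1,1)}1_{[1,\infty)}$ is harmonic in $(-1,1)$. It takes constant values $u_+$ on $(0,1)$ and $u_-$ on $(-1,0)$. Conditioning on the first jump gives
$$\tfrac32(u_+-u_-)=(u_+-u_-)\,\gamma((0,1))+\gamma([1,\infty)).$$
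So $u_+\ne u_-$, and this harmonic function has no continuous version on $(-1,1)$.

## References

[Bar] M. T. Barlow, Some remarks on the elliptic Harnack inequality, *Bull. London Math. Soc.* 37 (2005).

[BBK] M. T. Barlow, R. F. Bass, T. Kumagai, Parabolic Harnack inequality and heat kernel estimates for random walks with long range jumps, *Math. Z.* 261 (2009).

[BCM] M. T. Barlow, Z.-Q. Chen, M. Murugan, Stability of EHI and regularity of MMD spaces, arXiv:2008.05152.

[BM] M. T. Barlow, M. Murugan, Stability of the elliptic Harnack inequality, *Ann. of Math.* 187 (2018).

[Bas] R. F. Bass, A stability theorem for elliptic Harnack inequalities, *J. Eur. Math. Soc.* 15 (2013).

[BC] R. F. Bass, Z.-Q. Chen, Regularity of harmonic functions for a class of singular stable-like processes, *Math. Z.* 266 (2010).

[CF] Z.-Q. Chen, M. Fukushima, *Symmetric Markov Processes, Time Change, and Boundary Theory*, Princeton University Press, 2012.

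[CKW1] Z.-Q. Chen, T. Kumagai, J. Wang, Elliptic Harnack inequalities for symmetric non-local Dirichlet forms, *J. Math. Pures Appl.* 125 (2019); arXiv:1703.09385.

[CKW2] Z.-Q. Chen, T. Kumagai, J. Wang, Stability of parabolic Harnack inequalities for symmetric non-local Dirichlet forms, *J. Eur. Math. Soc.* 22 (2020).

[DKP] A. Di Castro, T. Kuusi, G. Palatucci, Nonlocal Harnack inequalities, *J. Funct. Anal.* 267 (2014).

[Eri] S. Eriksson-Bique, On the Resistance Conjecture, arXiv:2602.05477.

[FOT] M. Fukushima, Y. Oshima, M. Takeda, *Dirichlet Forms and Symmetric Markov Processes*, 2nd ed., de Gruyter, 2011.

[KM] N. Kajino, M. Murugan, On the conformal walk dimension: quasisymmetric uniformization for symmetric diffusions, *Invent. Math.* 231 (2023); arXiv:2008.12836.

[Mal] J. Malmquist, Towards a characterization of elliptic Harnack inequality for jump processes, arXiv:2511.08956.

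[Mur] M. Murugan, A simplified characterization of stable-like heat kernel estimates, arXiv:2602.06388.

[Tol] X. Tolsa, BMO, $H^1$, and Calderón–Zygmund operators for non doubling measures, *Math. Ann.* 319 (2001).
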